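\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\eff}{eff}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\score}{sc}

\begin{document}

\title{Growth Constants of Lattice Paths in Convex Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential growth of every lattice path model confined to a rational convex polyhedron. There is no condition on the dimension, the finite step set, the starting point or the prescribed endpoint. On each residue class of a suitable modulus, the number $q_n$ of walks is eventually zero or satisfies $\log q_n=n\log K-c\,n^{1/3}+o(n^{1/3})$. The constant $K$ is a computable algebraic number. It is given by a best half space bound, provided that the half space may change finitely many times along the walk. The constant $c$ is expressed through Dirichlet eigenvalues of polyhedra. The result covers the runs of an arbitrary vector addition system, and yields an inherently ambiguous language for these systems.
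\end{abstract}

\maketitle

\section{Introduction}

The first thing to ask about a lattice path model is how fast its counting sequence grows. For walks in an orthant, Johnson, Mishna and Yeats~\cite{JMY} proposed a simple answer. Each half space containing the orthant gives an upper bound on the growth constant, and they conjectured that the least of these bounds is exact. Garbit and Raschel~\cite{GR} proved this for genuinely $d$-dimensional walks that start far enough inside a convex cone, when the steps do not lie in a half space opposite to the cone. Under nondegeneracy hypotheses, finer estimates are due to Denisov and Wachtel~\cite{DW} and to Duraj~\cite{Du}.

Without such hypotheses the formula fails. In the quarter plane with steps $(1,-1)$, $(-1,1)$, $(-1,-1)$, the best half plane gives $2$, while the walks from $(N,0)$ have growth constant $2\cos\frac{\pi}{N+2}$~\cite[Section 4]{GR}. Garbit~\cite{Ga} showed that in an orthant the formula is restored in the limit where the starting point goes to infinity. This leaves open the growth constant of a given model.

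The remaining models form a very large class. With prescribed endpoints they include all vector addition systems, for which even the existence of one walk cannot be decided in primitive recursive time~\cite{CO,Le}. Their growth constants cannot be read from an algebraic equation for the generating function, which already in the quarter plane need not be D-finite~\cite{BRS}. To our knowledge, it was not known that these constants exist as limits along residue classes, or that they are algebraic.

This paper gives the growth constant, and the next term of $\log q_n$, for all of these models. The guiding principle is the following.
\begin{quotation}\noindent\emph{Up to a bounded error, the walks of a model obey one of finitely many systems of linear constraints. Conversely, a path that violates such a system by at most $s$ can be completed to a walk by inserting $O(s)$ steps.}
\end{quotation}
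We derive this from the decomposition of Mayr, Kosaraju and Lambert~\cite{Ma,Ko,La}, in the form given by Leroux and Schmitz~\cite{LS}. It is a quantitative version of Lambert's iteration lemma. A qualitative version, with no control on lengths, was used by Czerwi\'nski, Hofman and Zetzsche~\cite{CHZ}. That the set of $n$ with $q_n>0$ is eventually periodic is a theorem of Hauschildt and Jantzen~\cite{HJ}. Once the constraints are linear, we change measure at the best half space, as in~\cite{GR}.

\subsection{Conventions and notation}
A \emph{model} consists of the following data.
\begin{enumerate}
\item A finite directed multigraph $G$ with edge set $E$, an initial vertex and a set of final vertices. Each edge $e$ carries a step in $\Z^d$ and a weight $\wt(e)>0$.
\item A region $\sR=\{x\in\R^d: u_i(x)+b_i\ge0,\ 1\le i\le f\}$, where the $u_i$ are integer linear forms and the $b_i$ are integers, and a starting point $a\in\sR\cap\Z^d$.
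\item A target $\sT\subseteq\Z^d$, defined by a Boolean combination of integer linear inequalities and congruences. The main cases are $\sT=\Z^d$ and a single point.
\end{enumerate}
A \emph{walk} is a path of $G$ from the initial vertex to a final vertex whose steps, taken from $a$, stay in $\sR$ and end in $\sT$. Its weight is the product of the weights of its edges. We write $q_n$ for the total weight of the walks of length $n$.

An ordinary step set is the case where $G$ has one vertex. Larger graphs are convenient but no more general. After taking the product of $G$ with a $2$-cycle there are no loops, and the current vertex can be recorded by one extra nonnegative coordinate per vertex.

The \emph{displacement} $\Delta(w)\in\Z^{d+1}$ of a word $w$ over $E$ is the sum of its steps, followed by its length. The last coordinate of $z\in\R^{d+1}$ is written $t(z)$, and the forms $u_i$ ignore it. The relative interior of a convex set is written $\ri$. The letter $C$ denotes constants that may change from line to line.

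\subsection{The main result and the plan of the paper}
Theorem~\ref{thm:main} states that every model has a modulus $m$ such that, on each residue class modulo $m$, either $q_n$ is eventually zero or
\[
q_n=K^n\exp\bigl(-c\,n^{1/3}+o(n^{1/3})\bigr).
\]
It gives formulas for $K>0$ and $c\ge0$. When the weights are algebraic, $K$ is algebraic and can be computed exactly. We do not determine the factors of smaller order, such as the power of $n$.

Section~\ref{sec:free} collects estimates for paths in a strongly connected graph. In Section~\ref{sec:main} we state a comparison between a model and finitely many simpler objects, called chains. We then state the main theorem, illustrate it, and deduce it from the comparison. The comparison is proved in Section~\ref{sec:klm}. Section~\ref{sec:apps} shows that convexity is needed for algebraicity, and gives an application to formal languages.

\section{Walks in a single phase}\label{sec:free}

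A \emph{phase} is a finite strongly connected directed multigraph $\Gamma$ with at least one edge. Its edges are labelled by elements of $E$, and the edges leaving a vertex have distinct labels. A path inherits the displacement and the weight of its label. Let $Z$ be the rational polyhedral cone generated by the displacements of closed paths, let $W$ be its linear span, and put $U=\{z\in W:t(z)=0\}$.

\subsection{The inventory and the entropy}
The material of this subsection is standard Perron--Frobenius theory; compare~\cite{GQ}. For $\theta\in\R^{d+1}$, let $M(\theta)$ be the adjacency matrix of $\Gamma$ in which an edge $e$ counts for $\wt(e)e^{\ip{\theta}{\Delta(e)}}$. Its Perron root $\rho(\theta)$ plays the role of the inventory. The function $P=\log\rho$ is analytic and convex. It is determined by the traces of the powers of $M(\theta)$, so it depends only on the projection of $\theta$ to $W$.

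Normalizing $M(\theta)$ by its Perron vector gives a Markov chain on $\Gamma$, with law $\Pr_\theta$ from any chosen vertex. For every path $\pi$ from that vertex,
\begin{equation}\label{eq:tilt}
\wt(\pi)\asymp{\Pr}_\theta(\pi)\exp\bigl(|\pi|P(\theta)-\ip{\theta}{\Delta(\pi)}\bigr),
\end{equation}
with constants locally uniform in $\theta$. The \emph{drift} of this chain is $\mu(\theta)=\nabla P(\theta)$. It lies in $Z$, and $t(\mu(\theta))=1$. The \emph{entropy} of $z\in Z$ is
\[
H(z)=\inf_\theta\bigl(t(z)P(\theta)-\ip{\theta}{z}\bigr).
\]

\begin{lemma}\label{lem:entropy}
\begin{enumerate}[(1)]
\item On $Z$, the function $H$ is positively homogeneous, superadditive and upper semicontinuous, and $|H(z)|\le Ct(z)$.
\item The closed paths of displacement $z$ have total weight at most $Ce^{H(z)}$.
\item For each $z\in\ri Z$ there are $\delta,C>0$ such that $\ip{\theta}{z}+\delta|\theta|\le C(1+\max(P(\theta),0))$ for all $\theta\in W$.
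\item The infimum defining $H(z)$ is attained at $\theta$ if and only if $z=t(z)\mu(\theta)$. It is attained whenever $z\in\ri Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $\theta$, the trace of $M(\theta)^l$ is at most $\rho(\theta)^l$ times the number of vertices. This gives (2). Applied to the powers of one closed path $\gamma$, it gives $\wt(\gamma)e^{\ip{\theta}{\Delta(\gamma)}}\le\rho(\theta)^{|\gamma|}$. Hence
\[
\ip{\theta}{z}\le t(z)(P(\theta)+C)\qquad(z\in Z).
\]
So $-Ct(z)\le H(z)\le P(0)t(z)$. The rest of (1) holds for any infimum of linear functions. For (3), apply the displayed inequality to $z+\delta\theta/|\theta|\in Z$.

The first statement of (4) follows from convexity. For the second, adding a constant to the last coordinate of $\theta$ adds that constant to $P$ and does not change the function being minimized. We may therefore restrict to $\theta\in W$ with $P(\theta)=0$, where the function is coercive by (3).
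\end{proof}

\subsection{The cost of confinement}\label{sec:conf}
Fix $\theta$ and write $\mu=\mu(\theta)$. Let $Y_l$ be the displacement of the first $l$ steps of a path, minus $l\mu$. Solving the Poisson equation of the chain gives $Y_l=X_l+g(\nu_0)-g(\nu_l)$, where $\nu_l$ is the $l$th vertex and $X$ is a $\Pr_\theta$-martingale whose increments depend only on the edge used.

These increments span $U$. Indeed, their sum along a closed path $\gamma$ is $\Delta(\gamma)-|\gamma|\mu$, and such vectors span $U$. Conversely, take a linear form vanishing on $U$. Its values on the increments sum to zero along closed paths, so they are the differences of a function on the vertices. That function is harmonic for the chain, hence constant.

Thus the asymptotic covariance of $Y$, which is the Hessian of $P$ at $\theta$, has range $U$. Let $B$ be Brownian motion in $U$ with this covariance. We use the martingale invariance principle~\cite{HH} in the following form. If $r\to\infty$ and $r(\theta_r-\theta)$ converges, then under $\Pr_{\theta_r}$, from any vertex,
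\begin{equation}\label{eq:clt}
\bigl(Y_{\lfloor r^2\tau\rfloor}/r\bigr)_{\tau\ge0}\Longrightarrow(B_\tau+b\tau)_{\tau\ge0},\qquad b=\lim r(\mu(\theta_r)-\mu)\in U.
\end{equation}

Let $F$ be the set of $i$ such that $u_i(\mu)=0$ and $u_i$ is not identically zero on $U$. For $y\in\R^{d+1}$ put
\[
Q(y)=\{v\in U:u_i(y+v)>0\text{ for all }i\in F\}.
\]
Let $\lambda(y)$ be the bottom of the Dirichlet spectrum on $Q(y)$ of minus the generator of $B$. We set $\lambda(y)=\infty$ if $Q(y)$ is empty, and $\lambda(y)=0$ if $F$ is empty. The function $\lambda$ is nonincreasing in each $u_i(y)$. Also $\lambda(y+v)=\lambda(y)$ for $v\in W=U\oplus\R\mu$.

The next lemma is a variant of Mogulskii's small deviation estimate~\cite{Mo}.

\begin{lemma}[Confinement Lemma]\label{lem:conf}
Fix $\eps>0$. Let $r\to\infty$ along a sequence, and consider paths of length $L$, where $L/r^2\to\infty$.
\begin{enumerate}[(1)]
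\item Suppose that $\theta_r=\theta+O(1/r)$ and $\lambda(y_r)\ge\lambda_0$, where $0\le\lambda_0<\infty$. Then
\[
{\Pr}_{\theta_r}\bigl(u_i(y_r+Y_l/r)\ge\eps\text{ for all }i\in F,\ l\le L\bigr)\le\exp\bigl(-(\lambda_0-o(1))L/r^2\bigr).
\]
\item Suppose that $u_i(y)\ge0$ for $i\in F$, and $\lambda(y)<\infty$. There is $A$ such that, for large $r$, the following event has $\Pr_\theta$-probability at least $\exp(-(\lambda(y)+\eps)L/r^2)$: for all $l\le L$,
\[
u_i(y+Y_l/r)\ge-\eps\ \ (i\in F),\qquad|Y_l|\le Ar,\qquad|Y_l|\le\eps r\ \text{ if }\min(l,L-l)\le r^2.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Both parts are trivial if $U=\{0\}$, so assume otherwise.

(1) By passing to subsequences we may assume that \eqref{eq:clt} holds. Kill the process $x+B_\tau+b\tau$ when it leaves $Q(y_r)$. Its density at time $1$ is bounded by a Gaussian. The drift term of its generator is antisymmetric, so its density at time $T\ge1$ has $L^2$ norm at most $Ce^{-\lambda_0T}$. For a large constant $A$, the event $|B_T|>AT$ has probability at most $Ce^{-\lambda_0T}$. By Cauchy--Schwarz on a ball of radius $AT$, the process survives until time $T$ with probability at most $CT^de^{-\lambda_0T}$, uniformly in $x$ and $r$.

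Fix $T$ and cut the path into blocks of $\lfloor Tr^2\rfloor$ steps. By \eqref{eq:clt}, the rescaled increments in a block can be coupled with $B_\tau+b\tau$ so that they differ by $o(1)$ with probability $1-o(1)$. Moreover $Y$ stays within $O(1)$ of $U$. The margin $\eps$ absorbs these errors. So, given the past, each block obeys the constraints with probability at most $CT^de^{-\lambda_0T}+o(1)$. Multiply these bounds and let $T\to\infty$.

(2) Let $Q'$ be the set of $v\in U$ with $|v|<A-1$ and $u_i(y+v)>-\eps/2$ for $i\in F$. It is a bounded convex neighbourhood of $0$. For large $A$ its principal eigenvalue is less than $\lambda(y)+\eps/4$. Take a closed ball $D\subset U$ about $0$, of radius less than $\eps/3$, with $2D\subset Q'$.

By the eigenfunction expansion, there is $T$ with the following property. From any point of $D$, Brownian motion stays in $Q'$ until time $T$, and ends in the interior of $D$, with probability at least $2e^{-(\lambda(y)+\eps/2)T}$. This event is open and $D$ is compact. So for large $r$ the same holds, without the factor $2$, for $X/r$ during $\lfloor Tr^2\rfloor$ steps.

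Now require $X/r$ to stay in $D$ for the first $\lceil r^2\rceil$ steps, then to perform such blocks, and finally to stay in $2D$ during a last stretch of between $r^2$ and $(T+2)r^2$ steps. The first and last requirements cost a constant factor. Since $Y=X+O(1)$, the claim follows.
\end{proof}

\section{Bounds for lattice path models in a polyhedron}\label{sec:main}

\subsection{Chains}
A \emph{chain} $\chi$ consists of phases $\Gamma_1,\dots,\Gamma_k$ with $k\ge1$, a residue class $\mP$ of integers, and a rational polyhedral cone $\mC\subseteq Z_1\times\dots\times Z_k$. Objects attached to $\Gamma_j$ carry the index $j$. For $z=(z_1,\dots,z_k)$ put
\[
t(z)=t(z_1)+\dots+t(z_k),\qquad y_j(z)=z_1+\dots+z_{j-1}.
\]
We require two properties.
\begin{enumerate}[(a)]
\item $u_i(y_j(z))\ge0$ for all $z\in\mC$, all $i$, and $1\le j\le k+1$.
\item There are $z^+\in\mC$ and $v_j\in W_j$ such that $z_j^+\in\ri Z_j$, and such that $u_i(y_j(z^+)+v_j)>0$ whenever $u_i$ is not identically zero on $W_j$.
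\end{enumerate}

A \emph{relaxed walk with slack $s$} is a tuple $(\gamma_1,\dots,\gamma_k)$, with $\gamma_j$ a closed path of $\Gamma_j$, that satisfies two conditions. First, $(\Delta(\gamma_j))_j$ is within distance $s$ of $\mC$. Second, $u_i(\Delta(w))\ge-s$ for every $i$ and every prefix $w$ of the concatenated labels. Let $a_N(\chi,s)$ be the total weight of the relaxed walks with slack $s$ and total length $N$.

\begin{thm}[Comparison]\label{thm:compare}
From a model one can compute a finite set of chains, independent of the weights, with the following properties for some constant $C$. For all large $n$,
\begin{equation}\label{eq:up}
q_n\le C\sum_{\chi:\,n\in\mP}\ \sum_{|N-n|\le C}a_N(\chi,C).
\end{equation}
For each of the chains, if $s\ge1$, $n\in\mP$ and $n\ge N+Cs$, then
\begin{equation}\label{eq:low}
q_n\ge C^{-(n-N)}(n+1)^{-2k}\,a_N(\chi,s).
\end{equation}
\end{thm}

The proof is in Section~\ref{sec:klm}. The present section applies to any finite set of chains satisfying \eqref{eq:up} and \eqref{eq:low}.

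\subsection{Bounds from half spaces}
The half spaces containing $\mC$ are given by the vectors $\theta=(\theta_1,\dots,\theta_k)$ in the dual cone $\mC^*=\{\theta:\ip{\theta}{z}\ge0\text{ for all }z\in\mC\}$. Such a vector chooses one normal direction for each phase. The best bound that they give is
\begin{equation}\label{eq:K}
K_\chi=\min_{\theta\in\mC^*}\ \max_{1\le j\le k}\rho_j(\theta_j).
\end{equation}
The \emph{loss} of $z\in\mC$, and the set of optimal shapes, are
\[
J(z)=t(z)\log K_\chi-\sum_jH_j(z_j),\qquad\mO=\{z\in\mC:t(z)=1,\ J(z)=0\}.
\]
Lemma~\ref{lem:dual} shows that the minimum exists, that $J\ge0$, and that $\mO$ is nonempty. Fix a minimizer $\theta$, and define $\mu_j$, $F_j$ and $\lambda_j$ from $\theta_j$ as in Section~\ref{sec:conf}. With the convention $0\cdot\infty=0$, put
\begin{equation}\label{eq:c}
c_\chi=\inf_{z\in\mC,\ z^*\in\mO}\Bigl(J(z)+\sum_jt(z_j^*)\,\lambda_j(y_j(z))\Bigr).
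\end{equation}
The first term is the price of making room for the walk, and the second is the price of staying within that room. The infimum is finite, because $Q_j(y_j(z^+))$ is nonempty by (b).

\begin{thm}[Main Theorem]\label{thm:main}
Given a model, let $m$ be a common multiple of the moduli of its chains, and let $n\to\infty$ in a fixed residue class modulo $m$. Consider the chains whose class $\mP$ contains this class. If there are none, then $q_n$ is eventually zero. Otherwise, let $K$ be the largest of their constants $K_\chi$, and let $c$ be the least $c_\chi$ among those with $K_\chi=K$. Then
\[
\log q_n=n\log K-c\,n^{1/3}+o(n^{1/3}),\qquad q_n\le n^{O(1)}K^n.
\]
Moreover $K$ is a semialgebraic function of the weights, defined over $\mathbb{Q}$ and computable from the model. In particular, if the weights are algebraic, then $K$ is an algebraic number whose minimal polynomial can be computed.
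\end{thm}

Three examples show what the formulas say.

\begin{example}[One half space]
Take an ordinary step set with inventory $S$, in the orthant, with $a=0$ and $\sT=\Z^d$. Suppose that some walk $w$ ends in the open orthant. One chain suffices, with $\Gamma_1=G$, $\mP=\Z$ and $\mC=\{z\in Z_1:u_i(z)\ge0\text{ for all }i\}$. To obtain \eqref{eq:low}, put a prefix of $www\cdots$ in front of the relaxed walk. Here $\mC^*=Z_1^*+(\R_{\ge0}^d\times\{0\})$, and adding an element of $Z_1^*$ does not decrease $\rho_1$. So
\[
K=\min_{x_1,\dots,x_d\ge1}S(x_1,\dots,x_d),
\]
which is the formula of~\cite{JMY,GR}. Taking $z=0$ gives $c=0$, since $Q_1(0)$ is a nonempty cone.
\end{example}

\begin{example}[Two half spaces]
Let $\sR=[0,\infty)$, $a=0$ and $\sT=\{0\}$. Let $G$ consist of an initial vertex whose loops have inventory $x+4/x$, a final vertex whose loops have inventory $4x+1/x$, and a zero step from the first to the second. Then $q_n=0$ for even $n$. For odd $n$, the choice $x=2$ in the first phase and $x=1/2$ in the second gives $K\le4$, and Dyck paths in the first phase show that $K=4$. A single value of $x$ for both phases gives at least $5$.
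\end{example}

\begin{example}[A stretched exponential]
Take the quarter plane with $a=0$ and $\sT=\Z^2$, and two vertices joined as above. The first has the loop $(1,1)$, and the second has the loops $\pm(1,-1)$. Then $K=2$, and the optimal shape spends all of its time in the second phase. Spending time $b$ in the first phase has loss $b\log2$, and opens an interval of length $2b$. So
\[
c=\min_{b>0}\Bigl(b\log2+\frac{\pi^2}{8b^2}\Bigr)=\frac32\Bigl(\frac{\pi\log2}{2}\Bigr)^{2/3}.
\]
The same balance is known for compressed paths~\cite{BGJL}. By Theorem~\ref{thm:main}, no model has a correction of larger order.
\end{example}

\subsection{The best half space}
We now fix a chain, and write $K=K_\chi$ and $c=c_\chi$ until the proof of Theorem~\ref{thm:main}. By Lemma~\ref{lem:entropy}, the loss $J$ is homogeneous, subadditive and lower semicontinuous.

\begin{lemma}\label{lem:dual}
The minimum in \eqref{eq:K} is attained, and is a computable semialgebraic function of the weights over $\mathbb{Q}$. We have $J\ge0$ on $\mC$. The set $\mO$ is nonempty, and each $z\in\mO$ satisfies $z_j=t(z_j)\mu_j$ for all $j$.
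\end{lemma}

\begin{proof}
Projecting each $\theta_j$ to $W_j$ preserves $\mC^*$ and the values $\rho_j$. Apply Lemma~\ref{lem:entropy}(3) to each $z_j^+$ and add. Since $\ip{\theta}{z^+}\ge0$, the sublevel sets of $\max_jP_j$ on $\mC^*\cap\prod_jW_j$ are bounded. So a minimizer $\theta$ exists.

Use the exponentials of the coordinates of $\theta$ as variables. Membership in $\mC^*$ is then one monomial inequality for each integer generator of $\mC$. The inequality $\rho_j\le\kappa$ holds if and only if $M_jv\le\kappa v$ for some positive vector $v$. So $K$ is first-order definable over the ordered field of reals, and the Tarski--Seidenberg theorem gives the claim about the weights.

Put $I_j(z_j)=t(z_j)P_j(\theta_j)-\ip{\theta_j}{z_j}-H_j(z_j)$. Then
\begin{equation}\label{eq:J}
J(z)=\ip{\theta}{z}+\sum_jt(z_j)\bigl(\log K-P_j(\theta_j)\bigr)+\sum_jI_j(z_j),
\end{equation}
and every term is nonnegative on $\mC$. By Lemma~\ref{lem:entropy}(4), $I_j(z_j)=0$ if and only if $z_j=t(z_j)\mu_j$.

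It remains to find a point of $\mO$. At the minimizer, some subgradient $z^*$ of $\max_jP_j$ satisfies $\ip{\theta'-\theta}{z^*}\ge0$ for all $\theta'\in\mC^*$~\cite[Theorem 27.4]{Ro}. Hence $z^*\in\mC$ and $\ip{\theta}{z^*}=0$. As a subgradient of a maximum, $z^*=(t_j\mu_j)_j$, where $t_j\ge0$, $\sum_jt_j=1$, and $t_j=0$ unless $P_j(\theta_j)=\log K$. All terms of \eqref{eq:J} vanish at $z^*$.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{lem:upper}
For fixed $s$, we have $a_N(\chi,s)\le N^{O(1)}K^N$ and $a_N(\chi,s)\le K^N\exp(-(c-o(1))N^{1/3})$.
\end{lemma}

\begin{proof}
Put $r=N^{1/3}$, and assume $a_N(\chi,s)>0$. The tuple of displacements of a relaxed walk takes $N^{O(1)}$ values. Let $\zeta$ be the value that carries the most weight. Choose $z'\in\mC$ within $s$ of $\zeta$. Since $z_j^+\in\ri Z_j$, there is a constant $C$ such that $z=z'+Cz^+$ satisfies $z_j-\zeta_j\in Z_j$ for all $j$. Then $z=\zeta+O(1)$ and $H_j(\zeta_j)\le H_j(z_j)+O(1)$.

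Each prefix $w$ of the path $\gamma_j$ satisfies
\begin{equation}\label{eq:stay}
u_i(y_j(z)+\Delta(w))\ge-C\quad\text{for all }i.
\end{equation}
Write $p_je^{H_j(\zeta_j)}$ for the total weight of the closed paths of $\Gamma_j$ that have displacement $\zeta_j$ and obey \eqref{eq:stay}. Then
\begin{equation}\label{eq:aN}
a_N(\chi,s)\le N^{O(1)}K^Ne^{-J(z)}\prod_jp_j.
\end{equation}
By Lemma~\ref{lem:entropy}(2) we have $p_j=O(1)$, which proves the first bound.

For the second bound we may pass to subsequences, and we may assume that $J(z)/r$ has a finite limit. We may also assume that $z/N$ converges to some $z^*$. By lower semicontinuity, $z^*\in\mO$.

Consider $j$ with $t(z_j^*)>0$. For a unit vector $e$, use $\theta_j+e/r$ in the definition of $H_j$. This gives
\[
I_j(z_j)\ge\frac1r\ip{e}{z_j-t(z_j)\mu_j}-O(N/r^2).
\]
Since $I_j(z_j)\le J(z)=O(r)$, we get $z_j-t(z_j)\mu_j=O(r^2)$. So $\zeta_j/t(\zeta_j)-\mu_j$ is a vector of $U_j$ of size $O(1/r)$. The Hessian of $P_j$ is invertible on $U_j$. By the inverse function theorem, there is $\eta_j=\theta_j+O(1/r)$ whose drift is $\zeta_j/t(\zeta_j)$. By \eqref{eq:tilt} and Lemma~\ref{lem:entropy}(4), $p_j$ is at most a constant times the largest $\Pr_{\eta_j}$-probability of \eqref{eq:stay} over all initial vertices.

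Fix $\eps>0$. Put $\tilde z=z/r+\eps z^+\in\mC$ and $y=y_j(\tilde z)+\eps v_j$, so that $\lambda_j(y)=\lambda_j(y_j(\tilde z))$. For $i\in F_j$, condition \eqref{eq:stay} implies
\[
u_i(y+Y_l/r)\ge\eps\,u_i(y_j(z^+)+v_j)-C/r.
\]
By (b), the right side exceeds a positive constant for large $r$. Pass to a subsequence on which each $\lambda_j(y_j(\tilde z))$ converges in $[0,\infty]$. Lemma~\ref{lem:conf}(1) gives
\[
\limsup r^{-1}\log p_j\le-t(z_j^*)\lim\lambda_j(y_j(\tilde z)).
\]
Also $J(z)/r\ge J(\tilde z)-\eps J(z^+)$. Insert these bounds in \eqref{eq:aN}, and use the pair $(\tilde z,z^*)$ in \eqref{eq:c}. We find
\[
\limsup r^{-1}\log\bigl(a_N(\chi,s)/K^N\bigr)\le-c+\eps J(z^+).
\]
As $\eps$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
As $n\to\infty$ in $\mP$, we have $q_n\ge K^n\exp(-(c+o(1))n^{1/3})$.
\end{lemma}

\begin{proof}
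Fix $\eps>0$, and choose $z$ and $z^*$ for which the expression in \eqref{eq:c} is less than $c+\eps$. Adding a small multiple of $z^+$ to $z$ increases $J$ arbitrarily little, and by (a) it does not increase any $\lambda_j$. So we may assume that $z_j\in\ri Z_j$ for all $j$. Put $t_j=t(z_j^*)$. Let $N$ be large and $r=N^{1/3}$. The constants in $O(\eps r)$ below do not depend on $\eps$, $z$ or $z^*$.

We build $\gamma_j$ in three parts, from a fixed vertex of $\Gamma_j$.

The first part is empty if $t_j=0$. Otherwise it is any path of length $L=\lfloor t_jN\rfloor$ in the event of Lemma~\ref{lem:conf}(2), for $\theta_j$ and $y=y_j(z)$. Its displacement is $Nz_j^*+O(\eps r)$. By \eqref{eq:tilt}, these paths have total weight at least
\[
\exp\bigl(NH_j(z_j^*)-rt_j\lambda_j(y_j(z))-O(\eps r)\bigr).
\]

The second part has length $\lfloor rt(z_j)\rfloor$, and its displacement after $l$ steps is within $r^{2/3}$ of $lz_j/t(z_j)$ for every $l$. By Lemma~\ref{lem:entropy}(4), some $\Pr_\eta$ has drift $z_j/t(z_j)$. Under this law the event has probability tending to $1$. So these paths have total weight at least $\exp(rH_j(z_j)-o(r))$.

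The third part closes the path with $O(1)$ edges.

The resulting tuples have displacement $Nz^*+rz+O(\eps r)$, and $Nz^*+rz\in\mC$. We check the condition on prefixes. During the second and third parts of $\gamma_j$, the position is within $O(\eps r)$ of $Ny_{j+1}(z^*)+ry$, where $y$ is on the segment from $y_j(z)$ to $y_{j+1}(z)$. Each $u_i$ is nonnegative there, by (a). After $l$ steps of the first part, the position is
\[
\bigl(Ny_j(z^*)+l\mu_j\bigr)+\bigl(ry_j(z)+Y_l\bigr)+O(\eps r).
\]
On the first bracket, $u_i$ is affine in $l$, and is nonnegative at $l=0$ and at $l=t_jN$. So it is at least $|u_i(\mu_j)|\min(l,L-l)$. Recall also that $u_i(y_j(z))\ge0$. There are three cases.
\begin{enumerate}
\item If $i\in F_j$, then $u_i$ is at least $-\eps r$ on the second bracket.
\item If $u_i(\mu_j)=0$ and $i\notin F_j$, then $u_i(Y_l)=O(1)$.
\item If $u_i(\mu_j)\ne0$, then either $|Y_l|\le\eps r$, or the first bracket contributes at least $|u_i(\mu_j)|r^2$, which dominates $|Y_l|\le Ar$.
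\end{enumerate}
So the tuples are relaxed walks with slack $s=C'\eps r$, for a constant $C'$.

Their lengths are $N+rt(z)+O(1)$. We have $\sum_jH_j(z_j^*)=\log K$ and $\sum_jH_j(z_j)=t(z)\log K-J(z)$. Hence, for one of these lengths $N'$,
\[
a_{N'}(\chi,s)\ge K^{N'}\exp\bigl(-cr-O(\eps r)\bigr).
\]
Given a large $n\in\mP$, take the largest $N$ with $N+rt(z)+2Cs\le n$, where $C$ is the constant in \eqref{eq:low}. Then $n-N'=2Cs+O(1)$ and $r\sim n^{1/3}$. Now \eqref{eq:low} gives $q_n\ge K^n\exp(-(c+O(\eps))n^{1/3})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The vanishing statement and both upper bounds follow from \eqref{eq:up} and Lemma~\ref{lem:upper}. The lower bound is Lemma~\ref{lem:lower}, for a chain that attains $K$ and $c$. The chains are computable and do not depend on the weights, so Lemma~\ref{lem:dual} gives the remaining claims.
\end{proof}

\section{From models to chains}\label{sec:klm}

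\subsection{The work of Mayr, Kosaraju and Lambert}
Let each letter of a finite alphabet have an \emph{effect} in $\Z^D$, and extend $\eff$ additively to words and to vectors of edge counts. A \emph{vector addition system with states} (VASS) is a finite directed graph with lettered edges, an input vertex and an output vertex. Its language from $c_{\rm in}\in\N^D$ to $c_{\rm out}\in\N^D$ consists of the labels of those paths from input to output that lead from $c_{\rm in}$ to $c_{\rm out}$ inside $\N^D$.

A \emph{KLM sequence} has the form
\[
\xi=(x_0,G_0,x_0')\,a_1\,(x_1,G_1,x_1')\cdots a_\kappa\,(x_\kappa,G_\kappa,x_\kappa'),
\]
where the $G_j$ are VASS, the $a_j$ are letters, and $x_j,x_j'\in(\N\cup\{\omega\})^D$. A vector \emph{matches} $x$ if it agrees with the finite entries of $x$. The language $\mL_\xi$ consists of the words $\sigma_0a_1\sigma_1\cdots a_\kappa\sigma_\kappa$ such that $\sigma_j$ labels a path of $G_j$ from input to output, and such that the word can be run inside $\N^D$, matching $x_j$ before $\sigma_j$ and $x_j'$ after it.

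The \emph{characteristic system} of $\xi$ is a linear system in unknowns $h=(m_j,\phi_j,m_j')_j$, where $\phi_j$ is indexed by the edges of $G_j$. It says that $m_j$ and $m_j'$ match $x_j$ and $x_j'$, that $\phi_j$ obeys Kirchhoff's law for a path from input to output, and that
\[
m_j'=m_j+\eff(\phi_j),\qquad m_j=m_{j-1}'+\eff(a_j).
\]
Every word of $\mL_\xi$ gives a nonnegative integer solution. Let $\mH$ be the cone of nonnegative real solutions of the associated homogeneous system.

A coordinate is \emph{fixed} in $G_j$ if every closed path of $G_j$ has effect zero on it. We call $\xi$ \emph{normal} if each $G_j$ is strongly connected and the following hold.
\begin{enumerate}[(N1)]
\item The characteristic system has a nonnegative integer solution.
\item Some integer vector $h^+\in\mH$ is positive on every edge and on every entry marked $\omega$.
\item If $i$ is fixed in $G_j$ and $x_j(i)$ is finite, then coordinate $i$, started at $x_j(i)$, stays nonnegative along every path from the input of $G_j$.
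\item Each $G_j$ has a closed path $\alpha_j$ at its input and a closed path $\beta_j$ at its output, with these properties for each coordinate $i$ that is not fixed. If $x_j(i)$ is finite, then $\alpha_j$ has positive effect on $i$, and keeps $i$ nonnegative when started at $x_j(i)$. If $x_j'(i)$ is finite, then $\beta_j$ has negative effect on $i$, and keeps $i$ nonnegative when it ends at $x_j'(i)$.
\end{enumerate}

\begin{thm}[Decomposition theorem {\cite{Ma,Ko,La}, \cite[Sections 3--5]{LS}}]\label{thm:klm}
Given a VASS, $c_{\rm in}$ and $c_{\rm out}$, one can compute finitely many normal KLM sequences, each with $x_0=c_{\rm in}$, such that the language of the VASS is the union of their languages.
\end{thm}

In the terms of~\cite{LS}, (N1) is ``satisfiable'', (N2) is ``saturated and unbounded'', (N3) follows from ``rigid'', and (N4) follows from ``pumpable''.

That paper identifies a letter with its effect. To distinguish letters of equal effect, add one coordinate per letter that counts its occurrences, starts at $0$, and is marked $\omega$ at the end. These coordinates can be deleted from the output. Indeed, if the count of a letter is marked finite at some place, then by (N2) no earlier $G_j$ contains that letter. By (N1), the constraint at that place then holds automatically.

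\subsection{Completing a path}
The construction in the next lemma follows the classical proof that $\mL_\xi$ is nonempty. What we add is that the inserted paths are arbitrary, and that the number of extra letters depends only on the slack. Let $\ell$ give each letter a length $0$ or $1$.

\begin{lemma}[Completion Lemma]\label{lem:repair}
Let $\xi$ be normal, and suppose that some edge of some $G_j$ has length $1$. There are a computable residue class $\mP\supseteq\ell(\mL_\xi)$ and a constant $C$ with the following property. Let $s\ge1$ and $h=(m_j,\phi_j,m_j')_j\in\mH$. For each $j$, let $\sigma_j$ be the label of a path of $G_j$ such that
\[
|\eff(\sigma_j)-\eff(\phi_j)|\le s,\qquad m_j+\eff(\sigma)\ge-s\ \text{ coordinatewise for every prefix $\sigma$ of $\sigma_j$}.
\]
Then, for each $n\in\mP$ with $n\ge\sum_j\ell(\sigma_j)+Cs$, some word of $\mL_\xi$ of length $n$ contains $\sigma_0,\dots,\sigma_\kappa$ as disjoint factors, in this order.
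\end{lemma}

\begin{proof}
Write $\phi(\pi)$ for the vector of edge counts of a path $\pi$. Replace $h^+$ by a large multiple, so that two things hold. First, $\psi_j^+=\phi_j^+-\phi(\alpha_j)-\phi(\beta_j)$ is at least $1$ on every edge. Second, each entry of $m_j^+$ or $m_j'^+$ marked $\omega$ exceeds the total variation of that coordinate along $\alpha_j$ and $\beta_j$. Then, for $i$ not fixed in $G_j$,
\begin{equation}\label{eq:room}
p=m_j^+(i)+\eff(\alpha_j)(i)\ge1,\qquad p'=m_j'^+(i)-\eff(\beta_j)(i)\ge1.
\end{equation}

\emph{Choice of a solution.} The length of a word is an affine function of the associated solution. Its linear part takes a value $\ell^+>0$ at $h^+$. Let $\mP$ be the set of its values on the integer solutions of the characteristic system, with no condition on signs. This set is a residue class.

Extend the path of $\sigma_j$ by $O(1)$ edges at each end to a closed path $\gamma_j$ at the input of $G_j$. Let $\tilde h$ be $h$ with each $\phi_j$ replaced by $\phi(\gamma_j)$, and put
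\[
N=\Bigl\lfloor\bigl(n-\textstyle\sum_j\ell(\sigma_j)\bigr)/\ell^+\Bigr\rfloor.
\]
The vector $\tilde h+Nh^+$ satisfies the characteristic system, and has length $n$, up to errors $O(s)$. Since $n\in\mP$, the exact system with length $n$ has integer solutions. They form a translate of a fixed lattice, of full rank in the space of real solutions. So one of them satisfies
\[
\hat h=\tilde h+Nh^++O(s).
\]
All implied constants depend only on $\xi$. By choosing $C$ large, we make $N/s$ as large as we need.

\emph{Construction of the word.} Fix $j$ and drop it from the notation. Let $\pi$ be a fixed path from input to output. The vector
\[
\psi=\hat\phi-N\phi(\alpha)-N\phi(\beta)-\phi(\gamma)-\phi(\pi)=N\psi^++O(s)
\]
is an integer circulation. Write $\psi=(N-N')\psi^++\psi'$, where $0\le N'\le N$, $N'=O(s)$, and the entries of $\psi'$ are positive and $O(s)$. By Euler's theorem, $\psi^+$ and $\psi'$ are the edge counts of closed paths $\delta$ and $\delta'$ at the input. The path
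\[
\alpha^N\,\gamma\,\delta^{N-N'}\,\delta'\,\pi\,\beta^N
\]
has edge counts $\hat\phi$, so it leads from $\hat m$ to $\hat m'$. We check that each coordinate $i$ stays nonnegative along it.

Suppose that $i$ is fixed. If $x(i)$ is finite, use (N3). If not, the coordinate stays within $O(1)$ of $\hat m(i)\ge N-O(s)$.

Suppose that $i$ is not fixed. During $\alpha^N$, the coordinate is nonnegative by (N4) if $x(i)$ is finite. If $x(i)=\omega$, it is at least $N-O(s)$ by the choice of $h^+$. The same argument, run backwards from $\hat m'$, handles $\beta^N$. During $\gamma$, the coordinate is at least $Np-O(s)$, by the hypothesis on prefixes. The effect of $\delta$ on it is $p'-p$. So after $\gamma$ and $l\le N$ copies of $\delta$, it is at least
\[
(N-l)p+lp'-O(s)\ge N-O(s).
\]
Every remaining point of the path is within $O(s)$ steps of one of these.

Joining these paths by the letters $a_j$ gives the required word.
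\end{proof}

\subsection{Proof of Theorem~\ref{thm:compare}}
\begin{proof}
\emph{Encoding.} Let the integer $C_0$ bound the absolute values of the coordinates of the steps. Represent a walk that is at $x$ at time $n$ by
\[
\bigl((u_i(x)+b_i)_{i\le f},\ x-a+C_0n\mathbf 1,\ n\bigr)\in\Z^{f+d+1}.
\]
The edge $e$, used as its own letter, has effect $\Lambda\Delta(e)$ for a fixed linear map $\Lambda$. The last $d+1$ coordinates never decrease. The first $f$ are nonnegative exactly when $x\in\sR$.

Consider the vectors of $\N^{f+d+1}$ whose last $d+1$ coordinates represent a point of $\sT$. They form a Presburger set. By~\cite{GS}, it is a computable finite union of sets $g_0+\N g_1+\dots+\N g_l$ with nonnegative $g_0,\dots,g_l$. For each of these sets, attach to the final vertices of $G$ a row of new vertices. The row is entered with effect $-g_0$. Its vertices carry one loop each, with effects $-g_1,\dots,-g_l$, and it leads by edges of effect zero to a new output vertex. The new edges carry distinct new letters of length $0$, which we call \emph{silent}. The letters of $E$ have length $1$.

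Let $\mL$ be the language of this VASS from the initial vector to $0$. Each of its words is a walk of the model followed by silent letters, and each walk occurs in this way.

\emph{The chains.} Apply Theorem~\ref{thm:klm}. A sequence in which no $G_j$ has a letter of $E$ accounts for only finitely many walks, and we discard it. For any other sequence, apply Lemma~\ref{lem:repair} with $h=0$ and $s$ large. It shows that any path labels of $G_0,\dots,G_\kappa$ occur, in this order, in some word of $\mL$.

In $\mL$, a silent letter never precedes a letter of $E$, and two distinct silent letters never occur in both orders. Therefore each $G_j$ that has an edge either uses only letters of $E$, or uses a single silent letter. Those of the first kind, which we call \emph{active}, precede those of the second kind. From now on we index the active graphs by $1,\dots,k$.

The path labels of an active $G_j$ form the language of an irreducible sofic shift. Such a shift has a computable irreducible right-resolving presentation~\cite[Section 3.3]{LM}. This is a phase $\Gamma_j$ with the same path labels as $G_j$. The cone $Z_j$ is the asymptotic cone of the displacements of these labels, so it is also generated by the closed paths of $G_j$.

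Take $\mP$ from Lemma~\ref{lem:repair}, and let $\mC$ be the image of $\mH$ under $h\mapsto z=(\Delta(\phi_j))_{1\le j\le k}$. The initial vector has no entry $\omega$, so in $\mH$ we have $m_j=\Lambda y_j(z)$ and $m_j'=\Lambda y_{j+1}(z)$. This gives (a). Let $z^+$ be the image of $h^+$. A strictly positive circulation is in the relative interior of the cone of nonnegative circulations, so $z_j^+\in\ri Z_j$. With $v_j=\Delta(\alpha_j)$, the rest of (b) is \eqref{eq:room}.

\emph{Proof of \eqref{eq:up}.} A walk of large length $n$ extends to a word of some retained $\mL_\xi$, and then $n\in\mP$. This word gives a nonnegative solution of the characteristic system. The nonnegative real solutions form a polyhedron with recession cone $\mH$, so they all lie within $O(1)$ of $\mH$.

Delete the connecting letters, lift the $k$ active factors to paths of the $\Gamma_j$, and close each path with $O(1)$ edges. We obtain a relaxed walk with bounded slack and length $n+O(1)$. The weight changes by a bounded factor, and the map is boundedly many to one.

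\emph{Proof of \eqref{eq:low}.} Take a relaxed walk with slack $s$ and length $N$. Choose $h\in\mH$ whose image is within $s$ of its displacements. In an active graph, let $\sigma_j$ be the label of $\gamma_j$. In a silent graph, repeat the letter as many times as the integer part of the total flow of $h$ there. In a graph with no edges, take the empty word.

The hypotheses of Lemma~\ref{lem:repair} hold with slack $O(s)$. In an active graph, the first $f$ coordinates are controlled by the condition on prefixes, and the others never decrease. In a silent graph, the path follows a segment between two nonnegative vectors.

So, for $n\in\mP$ with $n\ge N+Cs$, some walk of length $n$ contains the labels of $\gamma_1,\dots,\gamma_k$ as disjoint factors. Its weight is at least $C^{-(n-N)}$ times that of the relaxed walk. A path in a phase is determined by its label and its first vertex. Hence each walk arises from $O((n+1)^{2k})$ relaxed walks, and \eqref{eq:low} follows after increasing $C$.
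\end{proof}

\section{Extensions and applications}\label{sec:apps}

For unit weights, Theorem~\ref{thm:main} excludes intermediate growth. On each residue class, $q_n$ is either bounded by a polynomial or grows exponentially.

The computation of $K$ cannot be made efficient in general. Add the zero step to a step set in an orthant, and prescribe both endpoints. The growth constant is then nonzero exactly when a walk exists. By~\cite{CO,Le}, no primitive recursive algorithm decides this when the dimension is part of the input.

Convexity cannot be dropped. Consider excursions of the simple walk on $\Z^3$, restricted to the union of a coordinate plane and the perpendicular axis. The excursions of the line and of the plane are counted by
\[
E_1(t)=(1-4t^2)^{-1/2},\qquad E_2(t)=\sum_{n\ge0}\binom{2n}{n}^2t^{2n}=\frac2\pi\mathbf K(4t),
\]
where $\mathbf K$ is the complete elliptic integral of the first kind. Splitting at returns to the origin, the excursions of the union are counted by $1/(E_1^{-1}+E_2^{-1}-1)$. As $t$ goes from $0$ to $1/4$, the denominator decreases from $1$ to $\sqrt3/2-1$. Its zero $t_0$ is the radius of convergence. If $t_0$ were algebraic, then $\mathbf K(4t_0)/\pi$ would be algebraic, contrary to Schneider's theorem~\cite{Sc}. So this growth constant is transcendental.

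We end with an application to ambiguity, in the spirit of Flajolet~\cite{Fl} for context-free languages and of Bostan, Carayol, Koechlin and Nicaud~\cite{BCKN} for Parikh automata. Let each edge of a VASS read one symbol of an input word, where different edges may read the same symbol. Czerwi\'nski and Orlikowski~\cite{CO2} found VASS languages that no boundedly ambiguous VASS accepts by final states. Theorem~\ref{thm:main} also handles acceptance by a final vector, and any subexponential ambiguity.

For a word $w$ over $\{\mathtt N,\mathtt S,\mathtt E,\mathtt W\}$, put $\score(w)=\max(|w|_{\mathtt N},|w|_{\mathtt S})+\max(|w|_{\mathtt E},|w|_{\mathtt W})$. Let
\[
\mL_0=\{w_1\#\cdots w_j\#\,\mathtt z^l:\ j\ge0,\ 0\le l\le\score(w_1)+\dots+\score(w_j)\}.
\]
A VASS of dimension one accepts $\mL_0$. In each block it guesses a vertical and a horizontal letter, and may add $1$ on reading either of them. It then subtracts $1$ for each $\mathtt z$.

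\begin{thm}
No VASS accepts $\mL_0$ with only $e^{o(n)}$ accepting runs on each word of length $n$. This holds in every dimension, whether acceptance is by final states or by a final vector.
\end{thm}

\begin{proof}
Suppose that such a VASS exists. Give weight $y$ to $\#$, weight $v$ to $\mathtt z$, and weight $1$ to the other symbols. The weighted words and the weighted runs then have the same radius of convergence $R(y,v)$. By Theorem~\ref{thm:main}, $R$ is semialgebraic.

Put $\Phi(t,x)=\sum_wt^{|w|}x^{\score(w)}$. This series converges on the connected domain $4|t|\max(1,|x|)<1$. When $vt>1$, the generating function of $\mL_0$ is within a factor $vt/(vt-1)$ of $\sum_j(yt\,\Phi(t,vt))^j$. So, for $x>1$ and $0<4tx<1$,
\[
R(y,x/t)=t\quad\Longleftrightarrow\quad yt\,\Phi(t,x)=1.
\]
Hence $\Phi$ is semialgebraic on an open set. By analytic continuation, it is an algebraic power series.

The quantity $2\score(w)-|w|$ is the $\ell^1$ norm of the endpoint of the planar walk $w$. So $\Phi(t/x,x^2)$ is an algebraic power series in $t$ and $x$, and its value at $x=0$ is $E_2(t)$. Dividing its equation by a power of $x$ and setting $x=0$ shows that $E_2$ is algebraic. This is false, since $E_2$ has a logarithmic singularity at $1/4$.
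\end{proof}

\end{document}
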